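\documentclass{amsart}
\usepackage{amssymb,amsfonts,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\RM}{\mathbb{R}\mathcal{M}}
\newcommand{\op}{{\rm op}}
\newcommand{\dgn}{\rightsquigarrow}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
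\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\DR}{DR}

\title{A Torelli theorem for the moduli of objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a connected dg algebra in characteristic zero is determined, up to Morita equivalence and passage to the opposite, by its moduli functor of perfect modules. Only families over smooth affine schemes are needed, and no compatibility with direct sums or shifts is assumed. In particular, smooth projective varieties with isomorphic stacks of perfect complexes are derived equivalent. We also show that a smooth proper dg algebra is Calabi-Yau as soon as its derived moduli stack is shifted symplectic, which is a converse to a theorem of To\"en, Yeung and Brav-Dyckerhoff.
\end{abstract}

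\maketitle

\tableofcontents

\section{Introduction}

Let $A$ be a dg algebra over a field $k$ of characteristic zero. For a commutative $k$-algebra $R$, the families of $A$-modules over $\Spec R$ form the space
\begin{equation*}
\cM_A(R) \, := \, \Perf(A\otimes R)^{\simeq}
\end{equation*}
of perfect modules and quasi-isomorphisms between them. If $A$ is smooth and proper, this is the functor of points of the moduli stack of objects of To\"en and Vaqui\'e \cite{TV07}.

The principle of Kontsevich and Rosenberg \cite{KR00} asks that a geometric structure on $A$ should induce the corresponding commutative structure on its moduli of modules. Its main instance concerns differential forms. In \cite{Yeu}, Yeung identifies each positive step of the Hodge filtration on the completed extended noncommutative de Rham complex with a shifted negative cyclic complex. A Calabi-Yau structure thereby becomes a closed noncommutative $2$-form, which induces a shifted symplectic structure on the moduli of representations \cite{Yeu2}. For the whole moduli stack of objects, this implication is due to Brav and Dyckerhoff \cite{BD}, after a sketch by To\"en \cite{Toe14} in the smooth and proper case.

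These results all go from $A$ to its moduli. We ask how much is lost on the way. The functor $\cM_A$ records only invertible morphisms, and it is not given together with a direct sum or a shift. We will moreover evaluate it only on \emph{smooth} $k$-algebras, which discards its derived structure and even its nilpotents. One piece of information is certainly lost, since taking duals gives $\cM_A\simeq\cM_{A^{\op}}$. For a product of algebras, this can be done in each factor separately.

We therefore call $A$ \emph{connected} if $A\not\simeq 0$ and there is an integer $a$ such that $0$ and $1$ are the only idempotents in $H_0(A)$ that commute with $H_j(A)$ for all $|j|\leq a$.%
\footnote{If $H_*(A)$ is bounded, or if $H_0(A)$ is finite dimensional, this just says that $H_*(A)$ is nonzero and is not a product of two nonzero graded algebras.}
Our main result is the following (see Theorem \ref{torelli}).

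\begin{thm}\label{intro_torelli}
Let $A$ and $A'$ be dg algebras, with $A$ connected. Then $\cM_A$ and $\cM_{A'}$ are equivalent as functors on smooth $k$-algebras if and only if $A$ is Morita equivalent over $k$ to $A'$ or to $(A')^{\op}$.
\end{thm}

Neither algebra is assumed to be smooth or proper. In the familiar cases, the theorem reads as follows.

\begin{cor}\label{intro_cor}
\begin{enumerate}
\item Connected smooth projective varieties $X$ and $Y$ have equivalent stacks of perfect complexes if and only if $D^b(X)\simeq D^b(Y)$.
\item For a connected smooth and proper dg algebra, the reduced underived moduli stack of objects determines the derived moduli stack.
\item Connected associative algebras $A$ and $A'$ have equivalent moduli of perfect complexes if and only if $A$ is derived equivalent to $A'$ or to $(A')^{\op}$.
\end{enumerate}
\end{cor}

The proof starts from the observation that the nerve of $\Perf(A)$ is visible in $\cM_A$. A chain of $n$ morphisms is the same as a map from $[\mathbb{A}^{n+1}/\Gm^{n+1}]$ to $\cM_A$ that sends the open point to $0$ and has a prescribed set of weights at the origin. The difficulty is that weights refer to the universal module, which an abstract equivalence need not respect. For example, if $A$ is proper, one can twist the universal module by its determinant on the components where its Euler characteristic vanishes. We show that weights are nevertheless preserved, up to one global sign, on objects whose class in $K_0$ is zero. These objects are enough to recover the category.

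We also reverse the implication for symplectic structures (see Theorem \ref{cy_global}). Here $\RM_A$ is the derived stack of \cite{TV07}, which classifies modules with finite dimensional total homology.

\begin{thm}\label{intro_cy}
Let $A$ be a dg algebra of finite type. If $\RM_A$ admits an $n$-shifted symplectic structure, then $\REnd_A(M)$ admits a right $(2-n)$-Calabi-Yau structure for every $k$-point $M$ of $\RM_A$. If $A$ is smooth and proper, then $\RM_A$ is $n$-shifted symplectic if and only if $A$ is $(2-n)$-Calabi-Yau.
\end{thm}

\begin{rem}
The closest earlier results that we know recover a variety. A curve of large enough genus is determined by a moduli stack of vector bundles on it \cite{ABGM}, and a variety can be recovered from a dg category together with a system of point objects \cite{TV15}. A classical analogue of Theorem \ref{intro_torelli} is that isomorphisms between general linear groups over rings come from isomorphisms and anti-isomorphisms of matrix rings \cite{Zel85}. Our use of $SL_3$ is in that spirit. The description of filtered and graded objects by maps from $[\mathbb{A}^1/\Gm]$ and $B\Gm$ is well known \cite{HL, Mou21}. The proof of Theorem \ref{intro_cy} uses the invariant theory behind the Loday-Quillen-Tsygan theorem, which is applied in the direction from Calabi-Yau structures to matrices in \cite{GGHZ}.
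\end{rem}

\begin{rem}
By Theorem \ref{intro_torelli}, the families of modules over smooth varieties determine the periodic cyclic homology of $A$, together with its Hodge filtration. For smooth and proper $A$ over $\mathbb{C}$, the lattice conjecture \cite{Bla16} predicts more, namely a formula for it in terms of the topology of such families. We do not prove that conjecture.
\end{rem}

\section{Families over quotient stacks}

Tensor products without subscript are over $k$, and gradings are homological. We regard dg categories as $k$-linear $\infty$-categories. A \emph{generator} of a stable category is an object that generates it as a thick subcategory. All test algebras $R$ are smooth over $k$. We put $\cA_R:=\Perf(A\otimes R)$ and $\cA'_R:=\Perf(A'\otimes R)$, and we write $[X,Y]_j:=H_j\RHom(X,Y)$. Then
\begin{equation}\label{homotopy_groups}
\pi_1(\cM_A(R),X) \, = \, [X,X]_0^{\times}\, , \qquad \quad \pi_2(\cM_A(R),X) \, = \, [X,X]_1
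\end{equation}
and the groups $[X,Y]_j$ commute with flat base change in $R$.

Let $\Gamma$ be a product of a split torus and copies of $SL_3$, acting on a smooth affine scheme $S$. We define $\cA([S/\Gamma])$ as the totalization of the categories $\cA_{\cO(S\times\Gamma^{\bullet})}$, and we write $\cM_A([S/\Gamma])$ for its maximal subgroupoid. By descent, its objects are the equivariant $A\otimes\cO(S)$-modules whose underlying module is perfect. Since $\Gamma$ is linearly reductive, these are the compact equivariant modules. They are generated by the modules $A\otimes\cO(S)\otimes W$, where $W$ runs over the irreducible representations of $\Gamma$.

Until the end of Section \ref{sec_torelli}, we fix an equivalence
\begin{equation*}
f \, : \, \cM_A \xrightarrow{\ \simeq\ } \cM_{A'}
\end{equation*}
of functors on smooth $k$-algebras. It induces equivalences on all the quotient stacks above, naturally with respect to equivariant maps $(S,\Gamma)\to(S',\Gamma')$. Notice that $f(0)=0$. Indeed, an object $X\in\cA_R$ is zero if and only if it has no nontrivial automorphism over $R[t^{\pm1}]$.

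A \emph{$\Gamma$-object over $R$} is an object of $\cA([\Spec R/\Gamma])$ for the trivial action. If $\Gamma$ is a torus, it is a finite sum $X=\bigoplus_w \chi_w\otimes X_w$ over characters $w$, and we put $\wt(X):=\{w : X_w\neq0\}$.

For a finite set $I$, let $\Theta^I:=[\mathbb{A}^I/\Gm^I]$, with coordinates $t_i$. When $I$ has one element we write $\Theta$. For $w\in\bZ^I$, let $\cO(w):=t^{-w}\cO$. We normalize characters so that this line bundle has weight $w$ at the origin. Then
\begin{equation}\label{hom_theta}
\RHom(\cO(w),\cO(w')) \, = \,
\begin{cases} k & \text{if } w_i\leq w'_i \text{ for all } i\\ 0 & \text{otherwise}\end{cases}
\end{equation}

\begin{lem}\label{sod}
Let $T$ be a split torus, let $\cE\in\cA(\Theta^I\times[\Spec R/T])$, and let $\bigoplus_{w,\nu}\chi_w\otimes\chi_\nu\otimes X_{w,\nu}$ be its fiber at the origin. Then $\cE$ is a finite iterated extension of the objects $\cO(w)\otimes\chi_\nu\otimes X_{w,\nu}$, each occurring once.
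\end{lem}

\begin{proof}
By \eqref{hom_theta}, the subcategories $\cO(w)\otimes\chi_\nu\otimes\cA_R$ are copies of $\cA_R$, and they are semiorthogonal for a suitable total order. They are idempotent complete and generate the category, so they form a semiorthogonal decomposition. Restriction to the origin identifies the components of $\cE$.
\end{proof}

\begin{defn}
Let $X$ and $X'$ be $\Gamma$-objects over $R$. We write $X\dgn X'$, and say that $X$ \emph{degenerates} to $X'$, if some object on $\Theta\times[\Spec R/\Gamma]$ has fiber $X$ at $1$ and fiber $X'$ at $0$. Here the $\Gm$-action on the fiber at $0$ is forgotten.
\end{defn}

This relation is preserved by $f$, and it is compatible with direct sums. By the Rees construction, an object with a finite filtration degenerates to its associated graded. In particular $X\dgn X\oplus Y\oplus Y[1]$ for all $X$ and $Y$. Conversely, suppose that $X\dgn X'$ as $T$-objects. By Lemma \ref{sod}, each $X_\nu$ is an iterated extension of objects whose direct sum is $X'_\nu$. Hence
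\begin{equation}\label{nakayama}
\wt(X)\subset\wt(X') \qquad \text{and} \qquad [X_\nu]=[X'_\nu] \ \text{ in } K_0(\cA_R)
\end{equation}

We call an object \emph{negligible} if its class in $K_0(\cA_R)$ is zero. The negligible objects form a stable subcategory $\cA^0_R\subset\cA_R$, functorial in $R$. Its idempotent completion is $\cA_R$, because every $Z\oplus Z[1]$ is negligible.

\begin{lem}\label{negligible}
Every negligible object degenerates to an object of the form $Z\oplus Z[1]$.
\end{lem}

\begin{proof}
Thomason's theorem \cite[Theorem 2.1]{Tho97} says that a dense strictly full triangulated subcategory is determined by the image of its $K_0$. Thus $\cA^0_R$ is the smallest such subcategory containing all $Z\oplus Z[1]$. Each of its objects therefore has a finite filtration with quotients of that form.
\end{proof}

\section{The nerve as a space of families}

A monotone map $\alpha:[m]\to[n]$ induces a map
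\begin{equation*}
\Theta^{[m]}\to\Theta^{[n]}\, , \qquad \quad t_i \, = \prod_{\alpha(j)=i}s_j
\end{equation*}
where the $s_j$ are the coordinates on the source. The same formula is used on the tori. This makes $\Theta^{[\bullet]}$ a cosimplicial stack, so that $\cM_A(\Theta^{[\bullet]}\times\Spec R)$ is a simplicial space. It depends only on the functor $\cM_A$.

An \emph{upper set} $J\subset[n]$ is either empty or of the form $\{i,\ldots,n\}$. Let $e_J\in\bZ^{[n]}$ be its indicator function, and let $\Sigma_n$ be the set of all $e_J$. Notice that $0\in\Sigma_n$.

\begin{prop}\label{nerve}
There is a map of simplicial spaces, natural in $R$,
\begin{equation*}
U_\bullet \, : \, \Fun([\bullet],\cA^0_R)^{\simeq} \, \longrightarrow \, \cM_A(\Theta^{[\bullet]}\times\Spec R)
\end{equation*}
It identifies $\Fun([n],\cA^0_R)^{\simeq}$ with the union of the components consisting of those $\cE$ such that
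\begin{enumerate}[(a)]
\item the fiber of $\cE$ at $(1,\ldots,1)$ is zero;
\item the fiber of $\cE$ at the origin has weights in $\Sigma_n$;
\item each weight summand of the fiber at the origin is negligible.
\end{enumerate}
\end{prop}

\begin{proof}
For an upper set $J$, let $K_J:=\cO(e_J)/\cO\in\Perf(\Theta^{[n]})$. Let $k_J\in\Fun([n],\Perf(k))$ be the diagram that is $k$ on $J$ and $0$ elsewhere. By \eqref{hom_theta} we have $\RHom(\cO,K_{J'})=0$, and hence
\begin{equation*}
\RHom(K_J,K_{J'}) \, = \, \RHom(k_J,k_{J'}) \, = \,
\begin{cases} k & \text{if } \emptyset\neq J\subset J' \\ 0 & \text{otherwise}\end{cases}
\end{equation*}
In both cases the nonzero spaces are spanned by the evident inclusions. Thus the $K_J$ and the $k_J$ span isomorphic ordinary $k$-linear categories.

Pullback along $\alpha$ sends $K_J$ to $K_{\alpha^{-1}J}$ and $k_J$ to $k_{\alpha^{-1}J}$. These identifications respect the inclusions and the composition of monotone maps. Since all mapping spaces are discrete, there is no further coherence to check, and we have an equivalence of simplicial $k$-linear categories. The $k_J$ generate $\Fun([n],\Perf(k))$. Passing to stable envelopes and tensoring with $\cA_R$, we obtain fully faithful functors
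\begin{equation*}
U_n \, : \, \Fun([n],\cA_R) \, \longrightarrow \, \cA(\Theta^{[n]}\times\Spec R)
\end{equation*}
natural in $[n]$ and $R$.

By Lemma \ref{sod}, condition (b) says that $\cE$ lies in the subcategory generated by the $\cO(e_J)\otimes\cA_R$. This subcategory has a semiorthogonal decomposition into $\cO\otimes\cA_R$ and the image of $U_n$. Restriction to $(1,\ldots,1)$ is an equivalence on the former and is zero on the latter. So (a) and (b) together describe the image of $U_n$.

Finally, put $X_{-1}=0$. A diagram $X_0\to\cdots\to X_n$ is an iterated extension of the diagrams $k_{\{i,\ldots,n\}}\otimes\cone(X_{i-1}\to X_i)$. The weight summands of its image at the origin are therefore these cones, together with a summand of class $-[X_n]$ in weight $0$. So (c) holds if and only if every $X_i$ is negligible.
\end{proof}

Condition (a) is preserved by $f$. The next section deals with (b) and (c).

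\section{The weights of an equivalence}

In this section $R$ is a polynomial algebra over $k$. We begin with the weights that can be read off from automorphisms.

\begin{lem}\label{adjoint}
Let $X$ be an $H$-object over $R$, where $H$ is a split torus, and let $j\in\{0,1\}$. Then the same nonzero characters of $H$ occur in $[X,X]_j$ and in $[fX,fX]_j$.
\end{lem}

\begin{proof}
We claim that a nonzero character $\alpha$ occurs in $[X,X]_j$ if and only if there is a nontrivial element $u(x)\in\pi_{j+1}(\cM_A(R[x]),X)$ such that
\begin{equation*}
u(x+y)=u(x)\,u(y) \qquad \text{and} \qquad h\cdot u(x)=u(\alpha(h)x)
\end{equation*}
These identities are taken over $R[x,y]$ and over $R[x]\otimes\cO(H)$ respectively, and $h$ acts through $\pi_1$. The existence of such an element is preserved by $f$, so the claim implies the lemma.

We use \eqref{homotopy_groups}. If $j=0$, then $u=\sum a_ix^i$ with $a_i\in[X,X]_0$. The first identity gives $a_i=a_1^i/i!$, so $a_1\neq0$, and the second says that $a_1$ has weight $\alpha$. Conversely, a nonzero $a\in[X_w,X_{w+\alpha}]_0$ has square zero, and we take $u=1+xa$. If $j=1$, then $u$ is an additive polynomial with coefficients in $[X,X]_1$. So $u=xa$, and the second identity again says that $a$ has weight $\alpha$.
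\end{proof}

\begin{defn}
An object $X\in\cA_R$ is \emph{linked} if it is nonzero and has no decomposition $X=X_1\oplus X_2$ into nonzero objects with $[X_1,X_2]_j=[X_2,X_1]_j=0$ for $j=0,1$.
\end{defn}

Equivalently, let $C(X)$ be the commutative ring of elements of $[X,X]_0$ that commute with $[X,X]_0$ and $[X,X]_1$. Then $X$ is linked if and only if $C(X)$ is nonzero and has no nontrivial idempotent.

\begin{lem}\label{linked_preserved}
An object $X$ is linked if and only if $fX$ is linked.
\end{lem}

\begin{proof}
By symmetry, it suffices to assume that $X$ is linked and that $fX=Y_1\oplus Y_2$ is a decomposition as in the definition. Let $H=\Gm^2$ act on $Y_1$ and $Y_2$ through its two projections, and transport this action to $X$. By Lemma \ref{adjoint}, $H$ acts trivially on $[X,X]_0$ and $[X,X]_1$. As $X$ is linked, it has a single weight. So some nonzero cocharacter of $H$ acts trivially on $X$, {\it i.e.,} the resulting $\Gm$-object is pulled back from $\Spec R$. The same then holds for $fX$. But a nonzero cocharacter acts nontrivially on $Y_1$ or on $Y_2$.
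\end{proof}

\begin{lem}\label{linking}
Let $G\in\cA_k$ be a linked generator, and let $X_0\in\cA_R$. For every sufficiently large finite interval $I\subset\bZ$, the following holds. If $X_1$ is a finite direct sum of the objects $G_R[i]$, $i\in I$, in which each of them occurs, then $X_0\oplus X_1$ is linked.
\end{lem}

\begin{proof}
We have $C(G_R)=C(G)\otimes R$. A polynomial ring over a commutative ring has no new idempotents, so $G_R$ is linked. Take $I$ nonempty and so large that $X_0$ is a retract of an iterated extension of objects $G_R[i]$ with $i\in I$.

Let $e\in C(X_0\oplus X_1)$ be an idempotent. It preserves each summand $G_R[i]$ and acts on it by $0$ or $1$. It commutes with the identity maps between copies of $G_R[i]$, and with the identity viewed in $[G_R[i],G_R[i+1]]_1$. So this value is the same on all summands, and we may assume that it is $0$. The image $X'$ of $e$ is then a summand of $X_0$ with $[G_R[i],X']_0=0$ for all $i\in I$. Hence $[X_0,X']_0=0$, and $X'=0$.
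\end{proof}

\begin{lem}\label{generators}
If $A$ is connected, then $\cA_k$ and $\cA'_k$ both have linked generators.
\end{lem}

\begin{proof}
Let $G=\bigoplus_{i=0}^{a}A[i]$, with $a$ as in the definition of connectedness. As in the previous proof, an idempotent in $C(G)$ acts on all summands by the same idempotent of $H_0(A)$. This idempotent commutes with $H_j(A)$ for $|j|\leq a$, so $G$ is linked.

Let $X=f^{-1}(A')$. By Lemma \ref{linking}, $X$ degenerates to a linked object $X\oplus Y\oplus Y[1]$. By Lemma \ref{linked_preserved}, the free module $A'$ degenerates to a linked object $G'$. By Lemma \ref{sod}, $A'$ is an iterated extension of summands of $G'$. Thus $G'$ is a generator.
\end{proof}

We come to the main step.

\begin{prop}\label{weights}
Suppose that $\cA_k$ has a linked generator. Then there is a sign $\varepsilon=\varepsilon(f)$ with the following property. Let $R$ be any polynomial algebra and $T$ any split torus, and let $X$ be a $T$-object over $R$ whose weight summands are negligible. Then the weight summands of $fX$ are negligible, and
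\begin{equation*}
\wt(fX) \, \subset \, \varepsilon\cdot\bigl(\wt(X)\cup\{0\}\bigr)
\end{equation*}
\end{prop}

\begin{proof}
Fix a linked generator $G$, and put $S=\wt(X)\cup\{0\}$.

\emph{Step 1: a degeneration with more symmetry.} For each $\lambda\in S$, use Lemma \ref{negligible} to choose $X_\lambda\dgn Z_\lambda\oplus Z_\lambda[1]$. Put $Y_\lambda=Z_\lambda$ for $\lambda\neq0$, and put $Y_0=Z_0\oplus\bigoplus_{i\in I}G_R[i]$ for a large interval $I$ containing $0$. Let $V_\lambda$ be a copy of $k^3$, and consider the group and the $\Gamma$-object
\begin{equation*}
\Gamma \, := \, T\times\prod_{\lambda\in S}SL(V_\lambda)\, , \qquad \quad
\widetilde X \, := \, \bigoplus_{\lambda\in S}\chi_\lambda\otimes V_\lambda\otimes(Y_\lambda\oplus Y_\lambda[1])
\end{equation*}
By Lemma \ref{linking}, the underlying object of $\widetilde X$ is linked. As $T$-objects, we have $0\dgn\widetilde X$ and $X\dgn\widetilde X$. Put $F=f\widetilde X$. Applying $f$ and using \eqref{nakayama}, we see that the weight summands of $fX$ are negligible, and that every weight of $fX$ is a $T$-weight of $F$. It remains to show that the $T$-weights of $F$ lie in $\varepsilon S$.

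\emph{Step 2: the possible weights of $F$.} Let $H\subset\Gamma$ be the diagonal maximal torus, and let $e^\lambda_1,e^\lambda_2,e^\lambda_3$ be the weights of $V_\lambda$. The weight lattice of $SL(V_\lambda)$ modulo its root lattice is $\bZ/3$, and each $e^\lambda_a$ has class $1$. By Lemma \ref{adjoint}, all characters of $H$ occurring in $[F,F]_0$ or $[F,F]_1$ belong to
\begin{equation*}
\Omega \, := \, \bigl\{ \, (\lambda+e^\lambda_a)-(\mu+e^\mu_b) \ : \ \lambda,\mu\in S, \ \ 1\leq a,b\leq 3 \, \bigr\}
\end{equation*}
An element of $\Omega$ with $\lambda=\mu$ is zero or a root of $\Gamma$. An element with $\lambda\neq\mu$ has nonzero class in exactly two of the groups $\bZ/3$.

Let $w$ be an $H$-weight of $F$, and let $\sigma$ be in the Weyl group. Since $F$ is a $\Gamma$-object, we have $F_w\cong F_{\sigma w}$. So $w-\sigma w$ occurs in $[F,F]_0$. It lies in the root lattice, and hence is zero or a root. Taking for $\sigma$ a reflection shows that $w$ pairs with every coroot to $0$ or $\pm1$. Its component in the factor $SL(V_\lambda)$ is therefore $0$ or some $\pm e^\lambda_a$. Taking for $\sigma$ a product of reflections from two different factors shows that at most one such component is nonzero. Thus $w$ has one of the forms
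\begin{equation*}
w=\nu+\eta\, e^\lambda_a \quad (\eta=\pm1) \qquad \text{or} \qquad w=\nu
\end{equation*}
where $\nu$ is a character of $T$. We give $w$ the \emph{label} $(\eta,\nu-\eta\lambda)$ in the first case, and $(0,\nu)$ in the second.

\emph{Step 3: there is only one label.} We claim that two weights $w,w'$ of $F$ with $w-w'\in\Omega$ have the same label. If both are of the second form, then $w=w'$. They cannot be of different forms, since $w-w'$ would then have nonzero class in exactly one group $\bZ/3$. So let $w=\nu+\eta e^\lambda_a$ and $w'=\nu'+\eta' e^\mu_b$.
\begin{itemize}
\item If $\lambda=\mu$, then $w-w'$ must be zero or a root. This gives $\eta=\eta'$ and $\nu=\nu'$.
\item If $\lambda\neq\mu$, then $w-w'=\pm\bigl((\lambda-\mu)+e^\lambda_{a'}-e^\mu_{b'}\bigr)$ for some $a',b'$. Comparing classes in $\bZ/3$ shows that $\eta$ and $\eta'$ both equal this sign. So $\nu-\nu'=\eta(\lambda-\mu)$.
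\end{itemize}
This proves the claim. Hence $F$ is a direct sum over labels, and the groups $[-,-]_0$ and $[-,-]_1$ between different summands vanish. By Lemma \ref{linked_preserved}, $F$ is linked, so all its weights have the same label $(\varepsilon,c)$. The roots of $SL(V_0)$ occur in $[\widetilde X,\widetilde X]_0$, and hence in $[F,F]_0$. Therefore $\varepsilon\neq0$, and the $T$-weights of $F$ lie in $\varepsilon S+c$.

\emph{Step 4: determining the label.} Let $X^\circ=V_0\otimes(G_R\oplus G_R[1])$. Then $X^\circ\dgn\widetilde X$ as $\Gamma$-objects. By \eqref{nakayama}, the $H$-weights of the nonzero object $fX^\circ$ are weights of $F$. On the other hand, $X^\circ$ is pulled back from the $SL_3$-object $k^3\otimes(G\oplus G[1])$ over $k$, so that $fX^\circ$ is pulled back from its image under $f$. In particular $T$ and the factors $SL(V_\lambda)$ with $\lambda\neq0$ act trivially on $fX^\circ$. Its weights are therefore of the form $\varepsilon e^0_a$, and $c=0$. This also shows that $\varepsilon$ is determined by the single $SL_3$-object $f(k^3\otimes(G\oplus G[1]))$. So it does not depend on $R$, $T$ or $X$.
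\end{proof}

\section{The Torelli theorem}\label{sec_torelli}

The previous two sections will give an equivalence of $\infty$-categories. To make it $k$-linear, we use that it varies in families.

Let $\cP$ be the category of finitely generated polynomial $k$-algebras and all $k$-algebra maps. Give $\mathcal{V}:=\Fun(\cP,\cD(\bQ))$ the pointwise tensor product $\otimes_\bQ$, and consider the lax symmetric monoidal functor
\begin{equation*}
L \, : \, \cD(k)\to\mathcal{V}\, , \qquad \quad L(W)(R)=W\otimes R
\end{equation*}
The next lemma is a multilinear form of the standard vanishing of the higher self-extensions of the additive group in characteristic zero ({\it cf.} \cite{Bre78}).

\begin{lem}\label{linear}
For all $r\geq0$ and $W_1,\ldots,W_r,W\in\cD(k)$, the map
\begin{equation*}
\RHom_k(W_1\otimes\cdots\otimes W_r,W) \, \to \, \RHom_{\mathcal V}(LW_1\otimes_\bQ\cdots\otimes_\bQ LW_r,LW)
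\end{equation*}
is a quasi-isomorphism. Consequently $L$ is fully faithful on associative algebra objects.
\end{lem}

\begin{proof}
The case $r=0$ holds because $k$ is initial in $\cP$. For $r\geq1$, both sides turn colimits in each $W_i$ into limits, so we may take $W_i=k$. Write $\cO=L(k)$, and let $C$ be the rational bar complex of the additive group $\cO$. The formula $[a_1|\cdots|a_j]\mapsto \frac{1}{j!}\, a_1\wedge\cdots\wedge a_j$ is a natural quasi-isomorphism
\begin{equation*}
C \, \xrightarrow{\ \simeq\ } \, \bigoplus_{j\geq0}\,(\Lambda^j_\bQ\cO)[j]
\end{equation*}
Multiplication by $2$ on the group acts by $2^j$ on the $j$-th summand. So on homology, $\RHom_{\mathcal V}(\cO^{\otimes r}[r],LW)$ is the part of $\RHom_{\mathcal V}(C^{\otimes r},LW)$ on which each of the $r$ doubling maps acts by $2$.

Now $C^{\otimes r}$ is equivalent to the bar complex of $\cO^r$, whose terms are free on corepresentable functors. By Yoneda, $\RHom_{\mathcal V}(C^{\otimes r},LW)$ is the product totalization of $W$ tensored with the complex of polynomial cochains on $\mathbb{G}_a^r$. This cochain complex is homotopy equivalent to its cohomology, the exterior algebra on the coordinates $x_1,\ldots,x_r$. The required eigenspace is therefore $W\cdot(x_1\cup\cdots\cup x_r)$. The class $x_1\cup\cdots\cup x_r$ corresponds to the multiplication $\cO^{\otimes r}\to\cO$, which proves the first statement. That statement says that $L$ is a fully faithful map of $\infty$-operads, and the second follows.
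\end{proof}

\begin{thm}\label{torelli}
Let $A$ be connected, and let $f:\cM_A\to\cM_{A'}$ be an equivalence of functors on smooth $k$-algebras. If $\varepsilon(f)=1$, then $A$ is Morita equivalent over $k$ to $A'$. If $\varepsilon(f)=-1$, then $A$ is Morita equivalent over $k$ to $(A')^{\op}$.
\end{thm}

\begin{proof}
By Lemma \ref{generators}, Proposition \ref{weights} applies to both $f$ and $f^{-1}$. The duality $\cM_{A'}\simeq\cM_{(A')^{\op}}$ changes the sign of all weights. After composing with it if necessary, we may assume that $\varepsilon(f)=1$. Then $\varepsilon(f^{-1})=1$ as well, as one sees by applying $f^{-1}f$ to a nonzero negligible object placed in weight $1$ for $\Gm$.

Let $R\in\cP$. Since $0\in\Sigma_n$, Proposition \ref{weights} shows that $f$ and $f^{-1}$ preserve the set of families satisfying conditions (a), (b) and (c) of Proposition \ref{nerve}. So $f$ restricts to an equivalence of simplicial spaces
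\begin{equation*}
\Fun([\bullet],\cA^0_R)^{\simeq} \, \simeq \, \Fun([\bullet],(\cA'_R)^0)^{\simeq}
\end{equation*}
natural in $R$. The functor $\mathcal{C}\mapsto\Fun([\bullet],\mathcal{C})^{\simeq}$ from $\infty$-categories to simplicial spaces is fully faithful \cite{Rez01, JT07}. We thus obtain equivalences $\cA^0_R\simeq(\cA'_R)^0$. Passing to idempotent completions gives equivalences of stable $\infty$-categories
\begin{equation*}
\Phi_R \, : \, \cA_R \xrightarrow{\ \simeq\ } \cA'_R
\end{equation*}
natural in $R\in\cP$.

Let $P=\Phi_k(A)$. It is a generator of $\cA'_k$, so the dg $k$-algebra $B=\REnd_{A'}(P)$ is Morita equivalent over $k$ to $A'$. By naturality, $\Phi_R$ sends $A\otimes R$ to $P\otimes R$. Taking endomorphism ring spectra, which are rational, gives an equivalence $L(A)\simeq L(B)$ of algebras in $\mathcal V$. By Lemma \ref{linear}, $A$ and $B$ are quasi-isomorphic as dg $k$-algebras.
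\end{proof}

Theorem \ref{intro_torelli} follows, since a Morita equivalence and the passage to the opposite both induce equivalences of moduli functors.

\begin{proof}[Proof of Corollary \ref{intro_cor}]
For (1), write $\Perf(X)=\Perf(A)$ and $\Perf(Y)=\Perf(A')$ by choosing generators. The algebra $A$ is proper, and it is connected because $D^b(X)$ is indecomposable \cite[Proposition 3.10]{Huy06}. We have $\cM_A(R)=\Perf(X\times\Spec R)^{\simeq}$, and similarly for $Y$. Since $\Perf(Y)^{\op}\simeq\Perf(Y)$, Theorem \ref{intro_torelli} gives the ``only if'' part. The converse holds because a derived equivalence is given by a Fourier-Mukai kernel \cite[Theorem 5.14]{Huy06}.

For (2), a stack has the same points with values in smooth algebras as its reduced underived truncation. Moreover $\RM_A\simeq\RM_{A^{\op}}$ by duality. So the claim follows from Theorem \ref{intro_torelli}. Part (3) is the special case of algebras concentrated in degree $0$.
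\end{proof}

\section{A converse of the Brav-Dyckerhoff theorem}

Let $B$ be a dg algebra with finite dimensional total homology $H$, and give $H$ a minimal $A_\infty$-structure modelling $B$. Put $W=(H[1])^*$. The $A_\infty$-structure is a differential $\delta$ on the completed tensor algebra $F=\prod_{\ell\geq0}W^{\otimes\ell}$. The noncommutative de Rham complex $\DR^\bullet(F)$ consists of series of nonempty cyclic words in $W\oplus dW$, where $\DR^p(F)$ is the part with $p$ letters from $dW$.

The \emph{length} of a word is its number of letters. The de Rham differential $d$ preserves length, $\delta$ strictly increases it, and each length component is finite dimensional. The length $2$ component of a form in $\DR^2(F)$ is a pairing on $H$, which we call its \emph{constant term}. In this section, degrees of forms are cohomological, as in \cite{PTVV}.

Recall that a right $(2-n)$-Calabi-Yau structure on $B$ is a cyclic cohomology class that induces a nondegenerate pairing on $H$ of that dimension. We use the following result of Kontsevich and Soibelman \cite[Section 10]{KS09}.

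\begin{thm}\label{ks}
The algebra $B$ admits a right $(2-n)$-Calabi-Yau structure if and only if there is a form $\eta\in\DR^2(F)$ of degree $n$ with $d\eta=\delta\eta=0$ whose constant term is nondegenerate.
\end{thm}

Replacing each letter of $W$ by a generic $m\times m$ matrix gives a complete free graded commutative algebra $(O_m,\delta)$. It is the Chevalley-Eilenberg algebra of the minimal model of $\mathfrak{gl}_m(B)$. Let $\Omega^\bullet(O_m)$ be its de Rham complex, completed with respect to length.

\begin{defn}
We say that $B$ is \emph{$n$-symplectic in rank $m$} if there is a cocycle in $\bigl(\prod_{p\geq2}\Omega^p(O_m),\,d+\delta\bigr)$ whose $2$-form component has degree $n$ and has a constant term that is nondegenerate on $H\otimes M_m(k)$.
\end{defn}

\begin{prop}\label{cy_local}
If $B$ is $n$-symplectic in rank $m$ for infinitely many $m$, then $B$ admits a right $(2-n)$-Calabi-Yau structure.
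\end{prop}

\begin{proof}
Fix one such $m\geq2$. The complex $(\Omega^\bullet(O_m),d)$ is exact in positive length. Filtering by length, we see that the $d$-closed $2$-forms make up a quasi-isomorphic subcomplex of $\prod_{p\geq2}\Omega^p(O_m)$. Coboundaries do not change the constant term. So we obtain $\omega\in\Omega^2(O_m)$ with $d\omega=\delta\omega=0$ and with nondegenerate constant term $\omega_2$.

The length $3$ part of $\delta\omega=0$ says that $\omega_2$ is invariant for the Lie bracket on $H\otimes M_m(k)$. Since $1\in H_0$, it is invariant under $\mathfrak{gl}_m(k)$, and hence under $GL_m$. Projecting each length component of $\omega$ to its invariant part, we may assume that $\omega$ is $GL_m$-invariant, without changing $\omega_2$.

For $\ell\leq m$, the $GL_m$-invariants in $(M_m(k)^*)^{\otimes\ell}$ have a basis of products of traces indexed by the symmetric group $S_\ell$ (see \cite[Chapter 9]{Lod98}). Therefore the trace map
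\begin{equation*}
{\rm Sym}\bigl(\DR^\bullet(F)\bigr) \, \to \, \Omega^\bullet(O_m)^{GL_m}
\end{equation*}
is bijective in lengths at most $m$. It commutes with $d$ and $\delta$, and both preserve the span of the products of two or more traces. Discarding these products, we obtain from $\omega$ an element $\eta_m$ of the finite dimensional vector space
\begin{equation*}
Z_m \, := \, \bigl\{\, \eta\in\DR^2(F)/(\text{length}>m) \ \text{ of degree } n \ : \ d\eta=\delta\eta=0 \,\bigr\}
\end{equation*}
Let $\beta_m$ be its constant term. Up to Koszul signs, we have
\begin{equation*}
\omega_2(a\otimes P,\,b\otimes Q) \, = \, \beta_m(a,b)\tr(PQ)+\gamma(a,b)\tr(P)\tr(Q)
\end{equation*}
for some pairing $\gamma$. The subspaces $H\otimes\mathfrak{sl}_m(k)$ and $H\otimes 1$ are complementary and orthogonal. So $\omega_2$ is nondegenerate on the first, which means that $\beta_m$ is nondegenerate.

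The spaces $Z_m$, for all $m\geq2$, form an inverse system of finite dimensional vector spaces. Their images in $Z_2$ stabilize, and by the Mittag-Leffler property the stable image is the image of $\varprojlim Z_m$. For a sufficiently large $m$ in our infinite set, $\beta_m$ lies in this stable image. So there is a form $\eta\in\DR^2(F)$ of degree $n$ with $d\eta=\delta\eta=0$ and constant term $\beta_m$. Now apply Theorem \ref{ks}.
\end{proof}

Notice that no compatibility between the symplectic structures in different ranks was needed.

\begin{thm}\label{cy_global}
Let $A$ be a dg algebra of finite type.
\begin{enumerate}
\item If $\RM_A$ admits an $n$-shifted symplectic structure, then $\REnd_A(M)$ admits a right $(2-n)$-Calabi-Yau structure for every $k$-point $M$.
\item If $A$ is smooth and proper, then $\RM_A$ admits an $n$-shifted symplectic structure if and only if $A$ is $(2-n)$-Calabi-Yau.
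\end{enumerate}
\end{thm}

\begin{proof}
Let $B=\REnd_A(M)$. The stack $\RM_A$ is locally geometric and locally of finite presentation \cite{TV07}, and $B$ has finite dimensional total homology. The tangent Lie algebra of $\RM_A$ at $M^{\oplus m}$ is $\mathfrak{gl}_m(B)$ \cite[Section 3.4]{BD}. Closed forms on the formal completion at this point are computed by the de Rham complex of the Chevalley-Eilenberg algebra $O_m$ \cite[Section 2]{CPTVV}. A symplectic structure on $\RM_A$ therefore makes $B$ $n$-symplectic in every rank, and (1) follows from Proposition \ref{cy_local}.

A smooth and proper dg algebra is of finite type \cite{TV07}, and its left and right Calabi-Yau structures correspond to each other \cite{GPS}. The ``only if'' part of (2) is the case $M=A$ of (1). The ``if'' part is the main theorem of \cite{BD}, which says that a left $(2-n)$-Calabi-Yau structure induces an $n$-shifted symplectic structure on $\RM_A$.
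\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGM}
D. Alfaya, I. Biswas, T. G\'omez, and S. Mukhopadhyay,
\textit{Torelli theorem for moduli stacks of vector bundles and principal $G$-bundles}, preprint.

\bibitem{Bla16}
A. Blanc,
\textit{Topological K-theory of complex noncommutative spaces},
Compos. Math. \textbf{152} (2016), 489--555.

\bibitem{BD}
C. Brav and T. Dyckerhoff,
\textit{Relative Calabi-Yau structures II: Shifted Lagrangians in the moduli of objects},
{\tt arXiv:1812.11913}

\bibitem{Bre78}
L. Breen,
\textit{Extensions du groupe additif},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{48} (1978), 39--125.

\bibitem{CPTVV}
D. Calaque, T. Pantev, B. To\"en, M. Vaqui\'e, and G. Vezzosi,
\textit{Shifted Poisson structures and deformation quantization},
J. Topol. \textbf{10} (2017), 483--584.

\bibitem{GPS}
S. Ganatra, T. Perutz, and N. Sheridan,
\textit{Mirror symmetry: from categories to curve counts},
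{\tt arXiv:1510.03839}

\bibitem{GGHZ}
G. Ginot, O. Gwilliam, A. Hamilton, and M. Zeinalian,
\textit{Large $N$ phenomena and quantization of the Loday-Quillen-Tsygan theorem},
Adv. Math. \textbf{409} (2022).

\bibitem{HL}
D. Halpern-Leistner,
\textit{On the structure of instability in moduli theory},
{\tt arXiv:1411.0627}

\bibitem{Huy06}
D. Huybrechts,
\textit{Fourier-Mukai Transforms in Algebraic Geometry},
Oxford University Press, 2006.

\bibitem{JT07}
A. Joyal and M. Tierney,
\textit{Quasi-categories vs Segal spaces},
Contemp. Math. \textbf{431} (2007), 277--326.

\bibitem{KR00}
M. Kontsevich and A. Rosenberg,
\textit{Noncommutative smooth spaces},
The Gelfand Mathematical Seminars 1996--1999, Birkh\"auser, 2000, 85--108.

\bibitem{KS09}
M. Kontsevich and Y. Soibelman,
\textit{Notes on $A_\infty$-algebras, $A_\infty$-categories and non-commutative geometry},
Lecture Notes in Phys. \textbf{757}, Springer, 2009, 153--219.

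\bibitem{Lod98}
J.-L. Loday,
\textit{Cyclic Homology},
second edition, Springer, 1998.

\bibitem{Mou21}
T. Moulinos,
\textit{The geometry of filtrations},
Bull. Lond. Math. Soc. \textbf{53} (2021), 1486--1499.

\bibitem{PTVV}
T. Pantev, B. To\"en, M. Vaqui\'e, and G. Vezzosi,
\textit{Shifted symplectic structures},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{117} (2013), 271--328.

\bibitem{Rez01}
C. Rezk,
\textit{A model for the homotopy theory of homotopy theory},
Trans. Amer. Math. Soc. \textbf{353} (2001), 973--1007.

\bibitem{Tho97}
R. W. Thomason,
\textit{The classification of triangulated subcategories},
Compos. Math. \textbf{105} (1997), 1--27.

\bibitem{Toe14}
B. To\"en,
\textit{Derived algebraic geometry},
EMS Surv. Math. Sci. \textbf{1} (2014), 153--240.

\bibitem{TV07}
B. To\"en and M. Vaqui\'e,
\textit{Moduli of objects in dg-categories},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{40} (2007), 387--444.

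\bibitem{TV15}
B. To\"en and M. Vaqui\'e,
\textit{Syst\`emes de points dans les dg-cat\'egories satur\'ees},
{\tt arXiv:1504.07748}

\bibitem{Yeu}
W.K. Yeung,
\textit{A higher Hodge extension of the Feigin-Tsygan Theorem},
arXiv preprint, 2022.

\bibitem{Yeu2}
W.K. Yeung,
\textit{Pre-Calabi-Yau structures and moduli of representations},
{\tt arXiv:1802.05398}

\bibitem{Zel85}
E. I. Zelmanov,
\textit{Isomorphisms of general linear groups over associative rings},
Siberian Math. J. \textbf{26} (1985), 515--530.

\end{thebibliography}
\end{document}
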